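\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=$(\mathrm{\arabic*})$}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sZ}{\mathscr{Z}}
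\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}

\title{Kato homology groups over fields of finite $p$-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Kato homology with $p$-primary coefficients in characteristic $p$.
In degree $0$ we compute it for every proper geometrically connected scheme over every field of finite $p$-rank. This extends a theorem of Hiranouchi and Sugiyama on products of curves over local and global fields.
In all degrees, we prove that the two fibers of a regular proper flat scheme over $k[[t]]$ have the same Kato homology, for any field $k$ of finite $p$-rank. For finite $k$ this was conjectured by Kato.
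We also obtain local-global principles over $k((t))$ and over function fields of curves over $k$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. For a field $K$ of characteristic $p$, put
\[
H^{n+1}_{p^r}(K)=H^1(K,W_r\Omega^n_{\log}),
\]
so that $H^2_{p^r}(K)=\Br(K)[p^r]$. Suppose that $F$ has characteristic $p$ and $[F:F^p]\le p^s$. To a scheme $X$ of finite type over $F$, Kato \cite[Sect.~1]{Kat86} attached a complex
\[
\cdots\to\bigoplus_{x\in X_j}H^{s+j+1}_{p^r}(F(x))\to\cdots\to\bigoplus_{x\in X_1}H^{s+2}_{p^r}(F(x))\to\bigoplus_{x\in X_0}H^{s+1}_{p^r}(F(x)),
\]
whose term of degree $j$ is indexed by the points of dimension $j$. Its homology groups are the \textbf{Kato homology groups} $KH^{(s)}_j(X,\Z/p^r)$. If $f\colon X\to\Spec(F)$ is proper, the corestrictions define
\[
f_*\colon KH_0^{(s)}(X,\Z/p^r)\to H^{s+1}_{p^r}(F).
\]
Hiranouchi and Sugiyama \cite[Thm.~1.1]{HS25a} proved that $f_*$ is bijective for smooth projective geometrically irreducible $X$ in two cases. In the first, $F$ is finite. In the second, $F$ is a local or a global field and $X$ is a product of curves with rational points. From the second case they deduced the degree $0$ part of Kato's global conjecture for such products, and that of his local conjecture when the curves have good reduction.

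We remove the restrictions on $F$ and on $X$. We then pass from degree $0$ to all degrees, still allowing an arbitrary residue field or field of constants.

\begin{thm}[Theorems \ref{thm:zero}, \ref{thm:local} and \ref{thm:global}]\label{thm:main}
Let $F$ be a field of characteristic $p$ with $[F:F^p]\le p^s$, and let $r\ge1$.
\begin{enumerate}
\item For every proper and geometrically connected scheme $X$ over $F$, the map
\[
f_*\colon KH_0^{(s)}(X,\Z/p^r)\to H^{s+1}_{p^r}(F)
\]
is bijective.
\item Let $F=k((t))$, and let $\sX$ be a regular scheme, proper and flat over $k[[t]]$. Then the residue map
\[
\Delta_j\colon KH_j^{(s)}(\sX_F,\Z/p^r)\to KH_j^{(s-1)}(\sX_k,\Z/p^r)
\]
is bijective for every $j\ge0$.
\item Let $F$ be the function field of a regular proper curve $B$ over a field $k$, and let $\sX$ be a regular scheme, proper and flat over $B$. With coefficients in $\Z/p^r$, there is a long exact sequence
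\[
\cdots\to KH_{j+1}^{(s-1)}(\sX)\to KH_j^{(s)}(\sX_F)\to\bigoplus_{v\in B_0}KH_j^{(s)}(\sX_{F_v})\to KH_j^{(s-1)}(\sX)\to\cdots.
\]
\end{enumerate}
\end{thm}

An analogue of (1) for coefficients prime to the characteristic is proved in \cite[Thm.~4.7]{HS25b}. For finite $k$, assertion (2) is the $p$-primary part of \cite[Conj.~5.1]{Kat86} in equal characteristic. Kato proved that conjecture for relative curves, and Kerz and Saito \cite{KS12} proved its prime-to-$p$ part. The arguments of \cite{JS09,KS12,Jan16} use weights to identify Kato homology with the homology of a dual complex. No such description exists over a general field. For instance, a smooth proper curve $X$ over a perfect field has $KH_1^{(0)}(X,\Z/p^r)=\Br(X)[p^r]$, which need not vanish.

We derive (2) from a descent theorem for function fields (Proposition \ref{prop:RZ}). That theorem needs no regular model, and it also gives the following Hasse principle.

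\begin{thm}[Theorem \ref{thm:hasse}]
Let $E$ be a finitely generated extension of $k((t))$ with $[E:E^p]=p^e<\infty$. Then the map
\[
H^{e+1}_{p^r}(E)\to\prod_vH^{e+1}_{p^r}(E_v^h)
\]
is injective. Here $v$ runs over the valuations of $E$, of any rank, which extend the $t$-adic valuation, and $E^h_v$ is the henselization.
\end{thm}

The descent theorem reduces to a Mayer--Vietoris sequence for the covering by $|y|\le1$ and $|y|\ge1$, where $y\in E^\times$. For curves and coefficients prime to $p$, sequences of this kind are due to Harbater, Hartmann and Krashen \cite{HHK14}. With coefficients $\Q_p/\Z_p$, the obstruction to exactness is generated by divisible subgroups, each defined on a single open subvariety. So it is enough to kill each of these subgroups on an alteration, whose degree may be divisible by $p$. On the alteration we remove a divisor which separates the two halves of the special fiber, and this allows the obstruction to be extended across that fiber (Section \ref{sec:MV}). Classes which extend in this way are killed by a vanishing theorem for semistable pairs (Section \ref{sec:ss}).

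The latter theorem is a $p$-primary form of the Lefschetz condition of \cite{JS09,SS10,KS12}, and the use of divisible coefficients is also taken from those papers and from \cite{Jan16}. Its proof rests on the full faithfulness theorem of de Jong and Kedlaya \cite{dJ98,Ked04}. Yoshida \cite{Yos03} applied de Jong's theorem in a similar way to abelian fundamental groups. Resolution of singularities is used only for surfaces.

Assertions (2) and (3) are relative to $k$. We do not address Kato's conjecture for varieties over finite fields in positive degrees, nor discrete valuation rings of mixed characteristic.

\subsection*{Notation}
The \textbf{$p$-rank} of a field $K$ is $\log_p[K:K^p]$. Except for the valuation rings in Section \ref{sec:KH}, schemes over $\mathbb{F}_p$ are separated and noetherian, with finite Frobenius morphism. Such schemes are excellent, and the $p$-rank $\delta(x)$ of the residue field $\kappa(x)$ is a dimension function on them. Cohomology of schemes is \'etale unless stated otherwise. We abbreviate ``strict normal crossings'' to snc. If $[F:F^p]<p^s$, all groups in Theorem \ref{thm:main} are zero, so from now on $[F:F^p]=p^s$.

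\section{Logarithmic Hodge--Witt sheaves of top degree}

\subsection*{The Cartier operator}
Let $V$ be a connected regular scheme whose function field has $p$-rank $e$. Put
\[
\omega=\Omega^e_{V/\mathbb{F}_p},\qquad \nu_r=W_r\Omega^e_{V,\log},\qquad\nu=\varinjlim_r\nu_r,\qquad H(V)=H^1(V,\nu).
\]
For disconnected $V$ we use this notation on each component. The sheaf $\nu_r$ is locally generated by symbols of units, and there are exact sequences
\begin{equation}\label{eq:basic}
0\to\nu_1\to\omega\xrightarrow{1-C}\omega\to0,\qquad 0\to\nu_r\to\nu_{r+r'}\to\nu_{r'}\to0,
\end{equation}
where $C$ is the Cartier operator \cite[Sect.~2]{Shi07}. If $V$ is affine, then $H^i(V,\nu_r)=0$ for $i\ge2$, and so $H(V)$ is divisible. For a field $K$ of $p$-rank $e$, we have $H^0(K,\nu_r)=K_e^M(K)/p^r$ by \cite[Cor.~2.8]{BK86}. Therefore the sequence
\begin{equation}\label{eq:coef}
0\to H^{e+1}_{p^r}(K)\to H(K)\xrightarrow{p^r}H(K)\to0
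\end{equation}
is exact.

The first assertion below is a variant of a theorem of Gabber and Orgogozo \cite{GO08}.

\begin{lem}\label{lem:cartier}
Let $V$ be a regular affine scheme of finite type over a ring $A$.
\begin{enumerate}
\item If $A$ is strictly henselian, then $H^1(V,\nu_r)=0$.
\item If $A^h$ is the henselization of $A$ along an ideal $J$, then the map $H^1(V,\nu_r)\to H^1(V\otimes_AA^h,\nu_r)$ is surjective.
\item If $A$ is regular local and henselian along a nonzero ideal $J$, then $H^1(A,\nu_r)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:basic} we may assume that $r=1$ and that $V$ is connected. Let $A'=A^h$ in (2), and $A'=A$ otherwise. Put $N=\Gamma(V,\omega)$ and $N'=N\otimes_AA'$. The group in question is $N'/(1-C)N'$.

Choose a normal projective compactification of $V$ over $A$. The forms whose poles along the boundary have order at most a given bound constitute a finitely generated $C$-stable submodule $N_1\subset N$, and these submodules exhaust $N$. The descending chain $C^i(N_1)$ stabilizes \cite[Prop.~2.14]{BB11}, say at $N_2=C(N_2)$. Since $A'$ is generated by $p$-th powers as an $A$-module, each class in $N'/(1-C)N'$ is represented in $A'N_2$ for some such $N_2$.

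Choose generators $n_1,\dots,n_g$ of $N_2$, and write $n_i=C(\sum_ja_{ij}n_j)$ with $a_{ij}\in A$. For $b\in A'^g$ we have
\[
(C-1)\Big(\sum_{i,j}b_i^pa_{ij}n_j\Big)=\sum_j\lambda_j(b)\,n_j,\qquad\text{where }\lambda_j(b)=b_j-\sum_ia_{ij}b_i^p .
\]
The map $\lambda$ is an \'etale, hence surjective, endomorphism of the group scheme $\mathbb{G}_a^g$. In case (1) it is surjective on $A$-points, which proves (1). In the other cases, Hensel's lemma shows that its image contains $(JA')^g$. Thus
\begin{equation}\label{eq:small}
JA'N_2\subset(1-C)N'.
\end{equation}
Now (2) follows because $A'=A+JA'$.

In (3) we can take $N_2=N$. Let $0\ne a\in J$. For $q=p^i$ large, $a$ is part of a basis of $A$ over $A^q$. By duality for the Frobenius morphism, $C^i(aN)=N$. Since $C$ is the identity on $N/(1-C)N$, the assertion follows from \eqref{eq:small}.
\end{proof}

\subsection*{Kato complexes}
For any scheme $X$, let $\cM_X=\cM_{X,r}$ be the complex of \'etale sheaves whose term of degree $-j$ is
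\[
\bigoplus_{\delta(x)=j}i_{x*}\nu_r,\qquad i_x\colon\Spec\kappa(x)\to X,
\]
and whose differentials are the residue maps of Milnor $K$-theory (cf.~\cite{Mos99,JSS14}). By Lemma \ref{lem:cartier} (1), we have $R^q(f\circ i_x)_*\nu_r=0$ for $q>0$ and every morphism $f\colon X\to Y$ of finite type. Hence $Rf_*\cM_X=f_*\cM_X$. Applied to open immersions, this gives
\begin{equation}\label{eq:shriek}
Ri^!\cM_X=\cM_Z\qquad\text{for a closed immersion }i\colon Z\to X.
\end{equation}
For proper $f$, the norm maps define a trace $Rf_*\cM_X\to\cM_Y$.

Applying $H^1(X,-)$ to each term of $\cM_X$ gives Kato's complex $KC(X,\Z/p^r)$, whose term of homological degree $j$ is $\bigoplus_{\delta(x)=j}H^{j+1}_{p^r}(\kappa(x))$. If $X$ is of finite type over a field of $p$-rank $s$, its homology in degree $j+s$ is $KH_j^{(s)}(X,\Z/p^r)$. Let $KC(X)$ be the colimit over $r$. By \eqref{eq:coef}, if $KC(X)$ is acyclic then so is $KC(X,\Z/p^r)$.

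We use the Gersten conjecture in the form proved by Shiho \cite[Sects.~4, 5]{Shi07}. Let $X$ be the spectrum of a regular local ring whose fraction field has $p$-rank $e$. Then the complexes $\Gamma(X,\cM_X)$ and $KC(X,\Z/p^r)$ are exact except at the generic term, where the kernels are $H^0(X,\nu_r)$ and $H^1(X,\nu_r)$. In particular $\cM_X\simeq\nu_r[e]$ on any connected regular scheme. For a regular divisor $Z$ on such a scheme, \eqref{eq:shriek} becomes
\begin{equation}\label{eq:purity}
H^{q+1}_Z(X,\nu_r)=H^q(Z,\nu_r).
\end{equation}
Shiho's theorem and Lemma \ref{lem:cartier} (3) give the following.

\begin{cor}\label{cor:local}
If a regular local ring $A$ is henselian along a nonzero ideal, then $KC(\Spec A)$ is acyclic.
\end{cor}

\begin{lem}\label{lem:insep}
For a finite purely inseparable extension $K'/K$ of fields of $p$-rank $c$, the norm $N\colon K_c^M(K')\to K_c^M(K)$ is bijective.
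\end{lem}

\begin{proof}
Suppose first that $K'=K^{1/p}$. Let $\phi\colon K^M_c(K')\to K^M_c(K)$ be the isomorphism induced by $a\mapsto a^p$. The maps $\res\circ N$, $\res\circ\phi$ and $N\circ\res$ are all multiplication by $p^c$. As $K^M_c(K)$ has no $p$-torsion \cite{Izh91}, $\res$ is injective, and so $N=\phi$. In general, apply this case to a tower $K\subset K'\subset K^{1/p^i}\subset K'^{1/p^i}$.
\end{proof}

\section{Semistable pairs}\label{sec:ss}

In this section and the next, $R=k[[t]]$, $F=k((t))$ and $S=\Spec(R)$. A divisor on an $R$-scheme is \textbf{horizontal} if it is flat over $R$. A \textbf{semistable pair} $(Y,D)$ consists of a projective strictly semistable $R$-scheme $Y$ and a horizontal divisor $D$, such that $D\cup Y_k$ is snc and all intersections of components of $D$ are strictly semistable over $R$ \cite[6.3]{dJ96}. The strata of $D\cup Y_k$ contained in $Y_k$ are then smooth over $k$. Our aim is the following result.

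\begin{prop}\label{prop:lef}
If $(Y,D)$ is a semistable pair and $V=Y\ssm D$ is affine, then $H(V)=0$.
\end{prop}

We may assume that $f\colon V\to S$ has pure relative dimension $n$. On a smooth affine variety over an algebraically closed field, cohomology with compact support of $\Z/p^r$ is concentrated in the degree equal to the dimension (cf.~\cite[Sect.~1]{KS12}). We apply this to $V_F$ and to the intersections of components of $V_k$, and find
\[
Rf_!\Z/p^r=\cG_r[-n]
\]
for a constructible sheaf $\cG_r$ on $S$. Its stalks are $L_0/p^r$ and $L/p^r$, where
\[
L_0=H^n_c(V_{\bar k},\Z_p),\qquad L=H^n_c(V_{\bar F},\Z_p)
\]
are free of finite rank. Let $I$ be the inertia group of $F$.

\subsection*{Invariant cycles}
For the analogue of the next lemma in mixed characteristic, see \cite{Wu17}.

\begin{lem}\label{lem:inv}
The specialization map $L_0\otimes\Q\to(L\otimes\Q)^I$ is bijective.
\end{lem}

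\begin{proof}
Base change to $\bar k[[t]]$ does not alter $L_0$, $L$ or $I$, so we assume $k=\bar k$. Put $\fS=W(k)[[t]]$, with the Frobenius lift $\sigma(t)=t^p$ and the log structure defined by $t$. Let $\cO_\cE$ be the $p$-adic completion of $\fS[1/t]$, and put $\cE=\cO_\cE[1/p]$. For $x=\sum x_it^i\in\cE$ and $0<\rho<1$, set $|x|_\rho=\sup_i|x_i|\rho^i$. Let $\cE^\dagger$ be the subfield of those $x$ with $|x|_\rho<\infty$ for some $\rho$. We embed $\cO_\cE$ into $W(\bar F)$ by $t\mapsto[t]$.

Let $D^{(a)}$ be the disjoint union of the $a$-fold intersections of components of $D$, with $D^{(0)}=Y$. Give these schemes the log structures defined by their special fibers. Let $K^\bullet$ be the total complex of
\[
R\Gamma_{\mathrm{cris}}(D^{(0)}/\fS)\to R\Gamma_{\mathrm{cris}}(D^{(1)}/\fS)\to\cdots,
\]
formed with log crystalline cohomology. It is a perfect complex, its formation commutes with base change, and its Frobenius $\varphi$ is an isogeny (\cite[Sect.~6]{Kat89}, \cite[Sect.~2]{HK94}). Put $M=H^n(K^\bullet)[1/p]$. This is a finite module over the principal ideal domain $\fS[1/p]$. It satisfies $\sigma^*M\simeq M$, so it is free. It carries the Gauss--Manin operator $\nabla$ for $t\,d/dt$, and $\nabla\varphi=p\varphi\nabla$.

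On each $D^{(a)}$, the fiber of $1-\varphi$ on the crystalline complex modulo $p^r$ is the \'etale sheaf $\Z/p^r$. Indeed, it suffices to check this for $r=1$. There the complex is the relative log de Rham complex, and $\varphi$ is the $p$-th power map in degree $0$ and is zero in positive degrees. The same holds over $\bar F$. Moreover, $1-\varphi$ is surjective on any finite module with a semilinear endomorphism over $\fS$ or over $W(\bar F)$. By proper base change, the specialization map is therefore the inclusion
\[
L_0\otimes\Q=M^{\varphi=1}\subset(M\otimes_\fS W(\bar F))^{\varphi=1}=L\otimes\Q .
\]

Let $x$ be an $I$-invariant element of the right side. Then $x\in M\otimes W(F^{\mathrm{perf}})$. The operator $\varphi$ preserves an $\cO_\cE$-lattice in $M\otimes\cE$, and every element of $W_r(F^{\mathrm{perf}})$ is sent into $\cO_\cE/p^r$ by a power of $\sigma$. So the equalities $x=\varphi^i(x)$ show that $x\in M\otimes\cE$. They also give $\nabla x=p^i\varphi^i(\nabla x)$, whence $\nabla x=0$.

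By Kedlaya's theorem \cite[Thm.~5.1]{Ked04}, base change of $(\varphi,\nabla)$-modules from $\cE^\dagger$ to $\cE$ is fully faithful. Thus $x\in M\otimes\cE^\dagger$. In a basis of $M$, the coordinate vector of $x$ satisfies $\sigma(x)=Ax$ for a matrix $A$ over $\fS[1/p]$. Hence there is a constant $c$ with $|x|_{\rho^p}\le c|x|_\rho$ for all $\rho$. Fix $\rho$ with $|x|_\rho<\infty$. For $j>0$ and all $i$, we obtain
\[
|x_{-j}|\le\rho^{jp^i}c^i|x|_\rho .
\]
So $x_{-j}=0$, which means that $x\in M$.
\end{proof}

\subsection*{Duality}
For a constructible sheaf $\cG$ of $\Z/p^r$-modules on $S$, write
\[
\Ext^a(\cG)=\Ext^a_{S,\Z/p^r}(\cG,\nu_r).
\]
The next lemma is proved by the usual reduction to Serre duality; compare \cite{Mos99,JSS14,Zha18}.

\begin{lem}\label{lem:dual}
We have $H^a(V,\nu_r)\simeq\Ext^a(\cG_r)$. If $\pi\colon S'\to S$ is the normalization in a finite extension of $F$, then $H^a(S',\nu_r)\simeq\Ext^a(\pi_*\Z/p^r)$.
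\end{lem}

\begin{proof}
For a proper morphism $g\colon X\to S$ and a constructible sheaf $\cF$ on $X$, the trace gives a map
\[
R\Hom_X(\cF,\cM_X)\to R\Hom_S(Rg_*\cF,\cM_S).
\]
We must show that it is an isomorphism for the extension by zero of $\Z/p^r$ from $V$ to $Y$, and for $\Z/p^r$ on $S'$. Both sides are exact in $\cF$. By \eqref{eq:shriek} and d\'evissage along the strata, it suffices to prove the corresponding statement for the constant sheaf on a scheme $X$ over $K=F$ or $K=k$. Here $X$ is either smooth and proper, or the spectrum of a finite extension. By Galois descent we may take $K$ separably closed, say of $p$-rank $c$. By \eqref{eq:basic} we may take $r=1$.

The case of a finite extension is Lemma \ref{lem:insep}. Let $X$ be smooth, proper and connected of dimension $d$. Serre duality gives
\[
H^a(X,\omega)=\Hom_K(H^{d-a}(X,\cO),\Omega^c_K),
\]
and $C$ corresponds to the transpose of the Frobenius. The subspace $H^{d-a}(X,\Z/p)\otimes K$ of $H^{d-a}(X,\cO)$ has a quotient on which the Frobenius is nilpotent, and $1-C$ is surjective on $\Omega^c_K$. So \eqref{eq:basic} shows that the cup product and the coherent trace induce an isomorphism
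\[
H^a(X,\nu_1)\simeq\Hom\big(H^{d-a}(X,\Z/p),H^0(K,\nu_1)\big).
\]
For $a=d$, both the coherent trace and the trace defined by norms are, up to sign, inverse to the Gysin map of a rational point. Hence they agree up to sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lef}]
Let $i$ and $j$ be the inclusions of the closed and the generic point of $S$. The stalks of $\nu_r$ are free, hence injective, over $\Z/p^r$. For a finite Galois module $N$ killed by $p^r$, we therefore have
\[
\Ext^a(j_!N)=H^a(F,\Hom(N,\nu_r)),\qquad\Ext^a(i_*N)=H^{a-1}(k,\Hom(N,\nu_r)).
\]
So $\Ext^3$ vanishes on all constructible sheaves. By Lemmas \ref{lem:dual} and \ref{lem:cartier} (3), we have $\Ext^a(\pi_*\Z/p^r)=0$ for $a\ge1$.

A constructible sheaf without sections supported at the closed point embeds into a finite sum of sheaves $\pi_*\Z/p^r$. Hence its $\Ext^2$ vanishes. For the sheaf $j_*N$, the cokernel of such an embedding again has no sections supported at the closed point. It follows that $\Ext^1(j_*N)=0$.

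By Lemma \ref{lem:inv}, the map $L_0\otimes\Q_p/\Z_p\to(L\otimes\Q_p/\Z_p)^I$ has finite kernel and cokernel. Taking $p^r$-torsion, we see that the kernel and the cokernel of $\cG_r\to j_*j^*\cG_r$ are killed by a nonzero integer independent of $r$. The same is then true of $\Ext^1(\cG_r)=H^1(V,\nu_r)$. Thus the divisible group $H(V)$ has finite exponent, and is zero.
\end{proof}

\section{A Mayer--Vietoris sequence}\label{sec:MV}

Let $E$ be a finitely generated extension of $F$, of $p$-rank $e$. Let $\bx=(x_1,\dots,x_m)$ be a family in $E^\times$, with $m\ge0$. For an $R$-algebra $A$, let $A^h$ now denote its henselization along $tA$. If the $x_i$ are regular functions on an $R$-scheme $V$, we put
\[
V_\bx=V\times_{\bA^m_R}\Spec R[T_1,\dots,T_m]^h .
\]
This scheme is pro-\'etale over $V$ and has the same special fiber. For $V=\Spec(E)$ it is the spectrum of $E_\bx=E\otimes_{R[\bx]}R[\bx]^h$, a finite product of separable algebraic extensions of $E$. For a finite extension $E'/E$, the kernel of $H(E_\bx)\to H(E'_\bx)$ is killed by $[E':E]$.

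\subsection*{Models}

\begin{dfn}
A \textbf{model} of $(E,\bx)$ is a regular integral projective $R$-scheme $Y$ with function field $E$, together with a horizontal divisor $D$, such that:
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item the support of $D\cup Y_k$ is an snc divisor;
\item each $x_i$ defines a morphism $Y\to\bP^1_R$ and is a unit outside $D\cup Y_k$;
\item $Y\ssm D$ is affine.
\end{enumerate}
We write $V(Y,D,\bx)$ for the affine open subset of $Y\ssm D$ on which all $x_i$ are regular.
\end{dfn}

Given (a) and (b), one can achieve (c) by adding a hypersurface section to $D$. Indeed, Bertini's theorem for regular schemes (\cite{GK23}, and \cite{Poo04} for finite $k$) gives a hypersurface over $k$ transversal to all strata in $Y_k$. Any lift of it to $R$ preserves (a), as one checks at closed points. In the same way, a semistable pair can be enlarged to a semistable pair satisfying (c).

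We need two theorems on alterations. Let $X$ be an integral projective flat $R$-scheme, and let $Z\subsetneq X$ be a closed subset containing $X_k$.
\begin{itemize}
\item[(A1)] There are a finite extension $R'$ of $R$, a semistable pair $(Y,D)$ over $R'$, and an alteration $Y\to X$ such that the preimage of $Z$ is $D\cup Y_k$ \cite[Thm.~6.5]{dJ96}.
\item[(A2)] Let $X\to\bP^1_R$ be dominant. There are projective alterations $Y\to X$ and $\sC\to\bP^1_R$ with regular sources, a compatible morphism $h\colon Y\to\sC$, and snc divisors $W_Y\subset Y$ and $W\subset\sC$, with the following properties. The divisor $W_Y$ is the union of the preimages of $Z$ and $W$, and $(Y,W_Y)\to(\sC,W)$ is log smooth \cite[Thm.~3.5]{IT14}.
\end{itemize}
Under an alteration, the preimage of a horizontal divisor may have vertical components. The next lemma shows that cohomology classes extend across them.

\begin{lem}\label{lem:pull}
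Let $g\colon Y'\to Y$ be an alteration of regular integral schemes, let $\Delta\subset Y$ be an snc divisor, and put $V=Y\ssm\Delta$. Let $V'\subset Y'$ be open. Suppose that every point of codimension one of $V'$ outside $g^{-1}(V)$ maps to a point $\eta$ which lies on fewer than $\dim\cO_{Y,\eta}$ components of $\Delta$. Then there is a homomorphism $H(V)\to H(V')$ compatible with restriction to the function fields.
\end{lem}

\begin{proof}
Let $j\colon V\to Y$ be the inclusion, and let $e$ be the $p$-rank of the function field. By Lemma \ref{lem:cartier} (1), $H^1(V,\nu_r)=H^1(Y,j_*\nu_r)$. So it suffices to show that pull-back maps $j_*\nu_r$ into the sheaf $\nu_r$ of $V'$. By the Gersten resolution, we must check that the residue vanishes at each point $\zeta$ as in the statement.

Let $t_1,\dots,t_a$ be equations of the components of $\Delta$ through $\eta=g(\zeta)$. Induction on $a$ and \eqref{eq:purity} show that the stalk of $j_*\nu_r$ at $\eta$ is generated by symbols in the $t_i$ and in units of $\cO^{\mathrm{sh}}_{Y,\eta}$. Choose a basis of the group of monomials in the $t_i$ of which $a-1$ members have order $0$ at $\zeta$. Then the residue of any such symbol comes from $K^M_{e-1}(K)/p^r$, where $K$ is generated over $\kappa(\eta)^{\sep}$ by $a-1$ elements. The $p$-rank of $K$ is at most
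\[
(e-\dim\cO_{Y,\eta})+(a-1)\le e-2 .
\]
Hence $K^M_{e-1}(K)/p^r=0$.
\end{proof}

\begin{prop}\label{prop:van}
Let $(Y,D)$ be a model of $(E,\bx)$, and put $V=V(Y,D,\bx)$. Then the map $H(V_\bx)\to H(E_\bx)$ is zero.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cartier} (2), we need only consider the image of $H(V)$. This group is divisible. So it suffices to find one finite extension $E'/E$ such that $H(V)\to H(E'_\bx)$ is zero. Put $\Delta=Y\ssm V$. We use induction on $m$.

Let $m=0$. By (A1), there are a semistable pair $(Y',D')$ with $Y'\ssm D'$ affine and an alteration $Y'\to Y$ such that the preimage of $D$ lies in $D'\cup Y'_k$. Each point of $Y_k$ lies on a component of the snc divisor $D\cup Y_k$ which is not in $\Delta=D$. So Lemma \ref{lem:pull} applies to $V'=Y'\ssm D'$, and $H(V')=0$ by Proposition \ref{prop:lef}.

Now let $\bx=(\bx',y)$. Suppose that $y$ is algebraic over $F$. If it is integral over $R$, then $V=V(Y,D,\bx')$ and the induction hypothesis applies. Otherwise $t$ is a unit in $R[\bx]$, and $E_\bx=0$. So we assume that $y$ is transcendental over $F$. Put $z=ty^N$, where $N$ exceeds the multiplicities of all components of $Y_k$.

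\smallskip\noindent\emph{Step 1: a model for $\bx'$.}
Apply (A2) to the closure of the graph of $z\colon Y\dashrightarrow\bP^1_R$ and to the preimage of $D\cup Y_k$. We obtain an alteration $g\colon Y'\to Y$ with function field $E'$, and a log smooth morphism $h\colon(Y',W_{Y'})\to(\sC,W)$. Outside $W$ the components of $W_{Y'}$ are smooth over $\sC$, so $W$ contains $\sC_k$. Let $\sC\to\sC_0\to\bP^1_R$ be the Stein factorization.

On each component of the special fiber of $\sC_0$, choose a closed point $c$ such that $z(c)\ne0$, the map $\sC\to\sC_0$ is an isomorphism near $c$, and $W$ is regular at $c$. Choose parameters $w_1,w_2$ at $c$, with $w_1$ an equation of $W$. As $R$ is henselian, $\Spec(\cO_{\sC,c}/w_2)$ is a closed horizontal curve. Let $\Sigma$ be the union of these curves. It is an ample divisor on $\sC_0$, so $\sC_0\ssm\Sigma$ is affine.

By the chart criterion for log smoothness \cite[Thm.~3.5]{Kat89}, the open strata of $W_{Y'}$ in $Y'_k$ are smooth over the curve $w_1=0$ near $c$. Hence $W_{Y'}\cup h^{-1}(\Sigma)$ is snc. Let $D'$ be its horizontal part together with a suitable hypersurface section. Then $(Y',D')$ is a model of $(E',\bx')$. Put $V''=V(Y',D',\bx')$, and let $V'\subset V''$ be the open subset where $z$ is regular.

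\smallskip\noindent\emph{Step 2: classes on $V$ pull back to $V'$.}
Let $\zeta$ be a point of codimension one of $V'$ outside $g^{-1}(V)$. Then $\eta=g(\zeta)$ lies in $Y_k$, and the members of $\bx'$ are regular at $\eta$. Suppose that all components of $Y_k$ through $\eta$ belong to $\Delta$. Then they are all poles of $y$. By the choice of $N$, the function $1/z$ lies in the maximal ideal of $\cO_{Y,\eta}$, which contradicts $\zeta\in V'$. So the hypothesis of Lemma \ref{lem:pull} holds, and we obtain $H(V)\to H(V')$.

\smallskip\noindent\emph{Step 3: approximation.}
The scheme $V''$ maps to the affine scheme $B=\bA_R^{m-1}\times_R(\sC_0\ssm\Sigma)$. Let $\widetilde B$ be the henselization of $B$ along the closed subset $t=z=0$, and put $\widetilde V=V''\times_B\widetilde B$. The function $z$ is regular on $\widetilde B$, so $\widetilde V$ maps to $V'$.

Map $\Spec R[T_1,\dots,T_m]^h$ to $\bP^1_R$ by $tT_m^N$. Its fiber product with $\sC_0$ is finite over it, hence henselian along $t$, and $z$ vanishes on its special fiber. This fiber product therefore avoids $\Sigma$ and maps to $\widetilde B$. It follows that $\Spec E'_\bx\to V''$ lifts to $\widetilde V$.

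Consequently, the image of $H(V)$ in $H(E'_\bx)$ lies in the image of $H(\widetilde V)$. By Lemma \ref{lem:cartier} (2), it lies in the image of $H(V'')$. But $H(V'')\to H(E'_{\bx'})$ is zero by induction.
\end{proof}

\subsection*{Separating the special fiber}

\begin{lem}\label{lem:sep}
Let $(Y,D)$ be a semistable pair, and write $Y_k=P+Q$ with effective divisors $P$ and $Q$. After a finite unramified extension of $R$, there are a divisor $Z\subset Y$ containing $P\cap Q$, a projective morphism $g\colon Y'\to Y$ which is an isomorphism outside $P\cap Q$, and a horizontal divisor $Z'\subset Y'$, with the following properties.
\begin{enumerate}
\item $Y'$ is regular, $g^{-1}(D)$ is horizontal, and the support of $Z'\cup g^{-1}(D)\cup Y'_k$ is snc.
\item $Y\ssm Z$ is an open subset of $Y'\ssm Z'$, whose complement $\Gamma$ lies in $Y'_k$. For every open $V\subset Y$, we have $H^*_\Gamma(g^{-1}(V)\ssm Z',\nu)=0$.
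\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ and $v$ be the canonical sections of $\cO(P)$ and $\cO(Q)$. Choose a line bundle $\cL$ with $\cL(-P)$ and $\cL(-Q)$ very ample. For sections $a$ and $b$ of these two bundles, let $Z$ be the divisor $au+bv=0$.

Starting from $Y_0=Y$, $P_0=P$ and $Q_0=Q$, let $Y_i\to Y_{i-1}$ be the blow-up of the intersection of a component of $P_{i-1}$ with a component of $Q_{i-1}$. Let $\Gamma_i$ be the exceptional divisor, and let $P_i$ and $Q_i$ be the strict transforms, with canonical sections $u_i$ and $v_i$. After finitely many steps $P_i$ and $Q_i$ are disjoint; this defines $Y'$. At each step both $u_{i-1}$ and $v_{i-1}$ vanish to order one along $\Gamma_i$. So $au_i+bv_i=0$ defines a divisor $Z_i$ on $Y_i$, and
\[
Y_i\ssm(Z_i\cup\Gamma_i)=Y_{i-1}\ssm Z_{i-1}.
\]
Let $Z'$ be the last of these divisors.

On the $\bP^1$-bundle $\Gamma_i$, the equation of $Z_i$ is linear along the fibers. Thus $\Gamma_i\ssm Z_i$ is an $\bA^1$-bundle over an open subset of the center. The sheaf $\nu$ has no cohomology on an $\bA^1$-bundle over a regular scheme. Indeed, by \eqref{eq:basic} it suffices to note that $C$ is locally nilpotent on the forms of top degree on $A[x]$, for a regular ring $A$. So (2) follows from \eqref{eq:purity}, applied at each step.

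It remains to choose $a$ and $b$ so that (1) holds. The pair $(u:v)$ defines a morphism from $Y'$ to a $\bP^1$-bundle over $Y$. The sections $(a,b)$ embed this bundle into a projective space, and $Z'$ is the preimage of a hyperplane. Let $T'$ be an open stratum of $g^{-1}(D)\cup Y'_k$ inside $Y'_k$. Since we have blown up strata, $T'$ is a torus bundle over an open stratum $T$ of $D\cup Y_k$. The character group of the torus is a saturated subgroup of the group of monomials in the equations of the components through $T$. The monomial $u/v$ is primitive, so it is either identically $0$ or $\infty$ on $T'$, or a primitive character of the torus. Hence $T'$ maps smoothly onto a section or a $\mathbb{G}_m$-bundle over $T$, and this image is smooth over $k$.

By Bertini's theorem, after a finite extension of $k$ if $k$ is finite, some hyperplane is transversal to all these images. Any lift of it to $R$ gives (1).
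\end{proof}

\begin{thm}\label{thm:MV}
For every $\bx$ and every $y\in E^\times$, the sequence
\[
0\to H(E_\bx)\to H(E_{\bx,y})\oplus H(E_{\bx,1/y})\to H(E_{\bx,y,1/y})\to0
\]
is exact.
\end{thm}

\begin{proof}
Let $U$ be a regular affine $F$-variety with function field $E$ on which the $x_i$ and $y$ are units. Put $A=R[T_1,\dots,T_m]^h$, and let $\cF$ be the derived direct image of $\nu$ under $y\colon U_\bx\to\bP^1_A$. By Gabber's theorem \cite{Gab94}, the cohomology of a torsion sheaf on a henselian pair is that of its restriction to the closed subscheme. Together with proper base change, this gives $R\Gamma(\bP^1_A,\cF)=R\Gamma(\bP^1_{A/t},\cF)$. Cover $\bP^1_{A/t}$ by the two standard charts, and apply Gabber's theorem to them and to their intersection. We get an exact sequence
\begin{equation}\label{eq:MVU}
H^0(U_{\bx,y,1/y},\nu)\xrightarrow{\partial}H(U_\bx)\to H(U_{\bx,y})\oplus H(U_{\bx,1/y})\to H(U_{\bx,y,1/y})\to0 .
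\end{equation}
We must show that $\partial$ becomes zero in the colimit over $U$.

The colimit of the first term is generated by elements $\beta\otimes\lambda$, where $\lambda\in\Q_p/\Z_p$ and $\beta=\{f_1,\dots,f_e\}$ is a symbol of units of $E_{\bx,y,1/y}$. Fix $\beta$, and choose $U$ so small that the $f_i$ are units on $U_{\bx,y,1/y}$. Then
\[
G=\partial(\beta\otimes\Q_p/\Z_p)\subset H(U_\bx)
\]
is divisible. So it suffices to find one finite extension $E'/E$ such that $G$ dies in $H(E'_\bx)$.

Apply (A1) to a projective compactification of $U$ over $R$ on which the $x_i$ and $y$ define morphisms to $\bP^1_R$. We obtain a semistable pair $(Y,D)$ over a finite extension of $R$, such that $Y_F\ssm D$ maps to $U$. Let $P$ be the union of the components of the special fiber on which $y$ vanishes, and let $Q$ be the union of the others. Take $Z$, $g\colon Y'\to Y$ and $Z'$ as in Lemma \ref{lem:sep}, passing to a connected component after the unramified extension if necessary. Let $E'$ be the function field of $Y'$. Let $V\subset Y\ssm D$ be the open subset where the $x_i$ are regular, and put $V^\circ=V\ssm Z$.

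Since $Z\supset P\cap Q$, the special fiber of $V^\circ$ is the disjoint union of $P^\circ=P\cap V^\circ$ and $Q^\circ=Q\cap V^\circ$. The function $y$ is regular along $P^\circ$. Its zeros lie in $D\cup P$, so $1/y$ is regular along $Q^\circ$.

Let $\xi\in G$, and pull it back to the generic fiber of $V^\circ_\bx$. The obstruction to extending it to $V^\circ_\bx$ lies in
\[
H^2_{P^\circ}(V^\circ_\bx,\nu)\oplus H^2_{Q^\circ}(V^\circ_\bx,\nu).
\]
By excision, the first component can be computed on $(V^\circ\ssm y^{-1}(\infty))_{\bx,y}$, which is a pro-\'etale neighborhood of $P^\circ$. The generic fiber of this scheme maps to $U_{\bx,y}$, where $\xi$ vanishes by \eqref{eq:MVU}. So the first component is zero. The same argument with $1/y$ applies to the second.

Thus $\xi$ extends to $V^\circ_\bx$. By Lemma \ref{lem:sep} (2) and excision, it extends further to $(g^{-1}(V)\ssm Z')_\bx$. By Lemma \ref{lem:sep} (1), adding a hypersurface section to $g^{-1}(D)\cup Z'$ gives a model $(Y',D')$ of $(E',\bx)$ with $V(Y',D',\bx)\subset g^{-1}(V)\ssm Z'$. Proposition \ref{prop:van} now shows that $\xi$ dies in $H(E'_\bx)$.
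\end{proof}

\section{Kato homology}\label{sec:KH}

\subsection*{Arbitrary fields}
In this subsection $F$ is any field of $p$-rank $s$. The argument does not use Sections \ref{sec:ss} and \ref{sec:MV}.

\begin{thm}\label{thm:zero}
If $X$ is proper and geometrically connected over $F$, then
\[
f_*\colon KH_0^{(s)}(X,\Z/p^r)\to H^{s+1}_{p^r}(F)
\]
is bijective.
\end{thm}

\begin{proof}
Put $K=F^{\sep}$ and $C_j=\bigoplus_{x\in(X_K)_j}K^M_{s+j}(K(x))/p^r$. These Galois modules are the terms of $f_*\cM_X$. As the terms of $\cM_X$ are $f_*$-acyclic, the Kato complex of $X$ is $H^1(F,C_\bullet)$. The functor $H^1(F,-)$ is right exact on $p$-primary torsion modules. So it suffices to show that
\[
C_1\to C_0\xrightarrow{N}K_s^M(K)/p^r\to0
\]
is exact.

By Lemma \ref{lem:insep}, the norms identify $C_0$ with $Z_0(X_{\bar F})\otimes K_s^M(K)/p^r$, and $N$ with the degree map. Hence $N$ is surjective, and its kernel is generated by the elements $([x]-[x'])\otimes a$.

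Any two closed points of $X_{\bar F}$ are joined by a chain of proper curves, and the Jacobians of their normalizations are divisible. So there is a finite extension $K'/K$ over which $x$ and $x'$ are rational and $[x]-[x']\in p^rCH_0(X_{K'})$. By Lemma \ref{lem:insep}, $a=N_{K'/K}(a')$ for some $a'$. Multiplying the rational equivalence by $a'$ shows that $([x]-[x'])\cdot a'$ is a boundary modulo $p^r$ on $X_{K'}$. Its push-forward to $X_K$ is $([x]-[x'])\otimes a$.
\end{proof}

\subsection*{Complete discrete valuation fields}
We return to $R=k[[t]]$ and $F=k((t))$. For a finitely generated extension $E/F$, let $\sZ_E$ be the set of valuation rings of $E$ which dominate $R$. Let $\sZ_E(\bx)$ consist of those which contain $\bx$. These subsets are quasi-compact, and they form a basis of the Zariski topology which is stable under finite intersections.

\begin{prop}\label{prop:RZ}
There is a sheaf $\cH_E$ on $\sZ_E$ such that, for every $\bx$,
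\[
H^0(\sZ_E(\bx),\cH_E)=H(E_\bx),\qquad H^i(\sZ_E(\bx),\cH_E)=0\quad(i>0).
\]
\end{prop}

\begin{proof}
Put $A=R[\bx]$. If $\sZ_E(\bx)$ is empty, then $t\in A^\times$ and $E_\bx=0$. Otherwise, suppose that $\sZ_E(\bx)\subset\sZ_E(y)$. Then $y$ is integral over $(1+tA)^{-1}A$. Since henselization commutes with finite extensions, $E_\bx=E_{\bx,y}$. So $\sZ_E(\bx)\mapsto H(E_\bx)$ is a well-defined presheaf on the basis.

The rest follows Tate's proof of his acyclicity theorem \cite{Tat71}. For $y_1,\dots,y_l\in E^\times$, the sets $\sZ_E(\bx,y_1^{\pm1},\dots,y_l^{\pm1})$, for the $2^l$ choices of signs, form a \emph{Laurent covering} of $\sZ_E(\bx)$. By Theorem \ref{thm:MV} and induction on $l$, its augmented \v Cech complex is exact. By Cartan's criterion, it remains to see that Laurent coverings are cofinal.

Let $\sZ_E(\bx)$ be covered by finitely many sets $\sZ_E(\bx_i)$, where we may assume that $1$ is a member of each $\bx_i$. Let $\Pi$ be the set of products $\prod_if_i$ with $f_i\in\bx_i$. Let $\Pi'\subset\Pi$ consist of those with at least one $f_i=1$. At each point of $\sZ_E(\bx)$, the largest absolute value on $\Pi$ is attained on $\Pi'$. Take the Laurent covering defined by the ratios of elements of $\Pi'$. On each of its members, a single element $\prod f_i$ of $\Pi'$ has the largest absolute value everywhere. If $f_i=1$, that member lies in $\sZ_E(\bx_i)$.
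\end{proof}

\begin{thm}\label{thm:hasse}
If $E$ has $p$-rank $e$, the map $H^{e+1}_{p^r}(E)\to\prod_{v\in\sZ_E}H^{e+1}_{p^r}(E_v^h)$ is injective.
\end{thm}

\begin{proof}
By \eqref{eq:coef} and Proposition \ref{prop:RZ}, the source injects into the product of the stalks of $\cH_E$. The stalk at a valuation ring $\cO$ is $H(E\otimes_\cO\cO^h)$. Let $v\in\sZ_E$ be the localization of $\cO$ at the prime $\sqrt{t\cO}$. The localization of the valuation ring $\cO^h$ at $\sqrt{t\cO^h}$ is a henselian local ring, because whether a pair is henselian depends only on its ideal. So $E\to E\otimes_\cO\cO^h$ factors through $E_v^h$, and the assertion follows.
\end{proof}

\begin{thm}\label{thm:local}
If $\sX$ is regular, proper and flat over $R$, then $KC(\sX,\Z/p^r)$ is acyclic. Equivalently,
\[
\Delta_j\colon KH_j^{(s)}(\sX_F,\Z/p^r)\to KH_j^{(s-1)}(\sX_k,\Z/p^r)
\]
is bijective for all $j$.
\end{thm}

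\begin{proof}
The two formulations are equivalent by the localization sequence. We show that $KC(\sX)$ is acyclic.

For an affine open subset $\Spec(A)\subset\sX$, the ring $A^h$ depends only on $\Spec(A/t)$. Let $\cK$ be the bounded complex of Zariski sheaves on $\sX_k$ associated with
\[
\Spec(A/t)\longmapsto KC(\Spec A^h).
\]
Its term of degree $j$ is $\bigoplus_{\delta(\eta)=j}\cK_\eta$. Here $\eta$ runs over points of $\sX$, and $\cK_\eta$ is associated with the presheaf $H(\Spec\kappa(\eta)\times_\sX\Spec A^h)$. We claim that
\begin{equation}\label{eq:pt}
R\Gamma_{\mathrm{Zar}}(\sX_k,\cK_\eta)=H(\kappa(\eta)).
\end{equation}

If $\eta\in\sX_k$, then $\cK_\eta$ is the constant sheaf $H(\kappa(\eta))$ on the closure of $\eta$, and the claim is clear. Otherwise put $E=\kappa(\eta)$. Since $\sX$ is proper, taking centers defines a continuous map $c\colon\sZ_E\to\sX_k$. The preimage of $\Spec(A/t)$ is empty if $\eta\notin\Spec(A)$. If $\eta\in\Spec(A)$, it is $\sZ_E(\bx)$, where $\bx$ generates the image of $A$ in $E$. Proposition \ref{prop:RZ} gives $Rc_*\cH_E=\cK_\eta$ and $R\Gamma(\sZ_E,\cH_E)=H(E)$. This proves \eqref{eq:pt}.

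Cohomology on a noetherian space commutes with direct sums. So \eqref{eq:pt} shows that the natural map
\[
KC(\sX)\to R\Gamma_{\mathrm{Zar}}(\sX_k,\cK)
\]
is a quasi-isomorphism. Up to here only the properness of $\sX$ has been used. The stalk of $\cK$ at $x$ is $KC(\Spec\cO_{\sX,x}^h)$. The ring $\cO^h_{\sX,x}$ is regular local and henselian along the nonzero ideal $(t)$. So every stalk is acyclic by Corollary \ref{cor:local}.
\end{proof}

Since the residue field is arbitrary, the theorem can be iterated.

\begin{cor}
Let $F_0$ be a finite field, and put $F_i=F_{i-1}((t_i))$. Let $X^{(i)}$ be smooth projective over $F_i$ for $0\le i\le s$, and suppose that $X^{(i)}$ has good reduction with special fiber $X^{(i-1)}$ for $i\ge1$. Then
\[
KH_j^{(s)}(X^{(s)},\Z/p^r)\simeq KH_j^{(0)}(X^{(0)},\Z/p^r)\qquad\text{for all }j.
\]
\end{cor}

\subsection*{Function fields of curves}
Let $k$ have $p$-rank $s-1$, and let $B$ be a connected regular proper curve over $k$ with function field $F$. For a closed point $v$ of $B$, let $\cO_v$ be the completed local ring and $F_v$ its fraction field.

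\begin{thm}\label{thm:global}
Let $\sX$ be regular, proper and flat over $B$. With coefficients in $\Z/p^r$, the restriction maps fit into a long exact sequence
\[
\cdots\to KH_{j+1}^{(s-1)}(\sX)\to KH_j^{(s)}(\sX_F)\to\bigoplus_{v}KH_j^{(s)}(\sX_{F_v})\to KH_j^{(s-1)}(\sX)\to\cdots.
\]
\end{thm}

\begin{proof}
The localization sequence for $\sX_F\subset\sX$ has the stated form, with $KH_j^{(s-1)}(\sX_{k(v)})$ in place of $KH_j^{(s)}(\sX_{F_v})$. Its boundary map at $v$ is the restriction to $F_v$ followed by $\Delta_j$. The scheme $\sX\times_B\Spec(\cO_v)$ is regular, so $\Delta_j$ is bijective by Theorem \ref{thm:local}.
\end{proof}

For finite $k$, we obtain the following cases of Kato's global conjecture \cite[Conj.~0.4]{Kat86}.

\begin{cor}
Let $F$ be a global field of characteristic $p$, and let $X$ be proper and geometrically connected over $F$.
\begin{enumerate}
\item There is an exact sequence
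\[
0\to KH_0^{(1)}(X,\Z/p^r)\to\bigoplus_vKH_0^{(1)}(X_{F_v},\Z/p^r)\to\Z/p^r\to0 .
\]
\item If $X$ has a regular projective flat model $\sX$ over $B$, then
\[
KH_j^{(1)}(X,\Z/p^r)\simeq\bigoplus_vKH_j^{(1)}(X_{F_v},\Z/p^r)\qquad\text{for }1\le j\le3 .
\]
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:zero} identifies the sequence in (1) with the $p^r$-torsion of the Hasse--Brauer--Noether sequence. For (2), the scheme $\sX$ is smooth and projective over a finite field. By Jannsen and Saito \cite[Thm.~0.3]{JS09}, $KH_j^{(0)}(\sX,\Z/p^r)=0$ for $1\le j\le4$. Now apply Theorem \ref{thm:global}.
\end{proof}

\end{document}
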